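\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{K-stability and extremal metrics of toric surfaces with at most eight fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 32Q26; Secondary: 14M25, 53C55.}
\keywords{Extremal metric, relative K-stability, toric surface.}

\begin{abstract}
We prove that every K\"ahler class on a smooth compact toric surface with at most eight fixed points contains an extremal metric. The number eight is optimal. By the reduction of Wang--Zhou and Li--Zhou through the homogeneous Monge-Amp\`ere equation, stability can only be lost along a straight crease of the moment polygon. We exclude such a crease by an inequality for concave functions of one variable. As a consequence, there is no relatively K-unstable Delzant octagon.
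\end{abstract}

\maketitle

\section{Introduction}

A basic question of Calabi \cite{Ca} asks which K\"ahler classes contain an extremal metric. For toric manifolds, Donaldson \cite{Do} turned it into the positivity of a linear functional $\cL$ on the convex functions of the moment polytope. On surfaces it is enough to test simple piecewise linear functions \cite{Do,WZ1}. Even so, it is difficult to decide the sign of $\cL$ on a whole K\"ahler cone.

On $\mathbb P^2$ and the Hirzebruch surfaces every class contains an extremal metric \cite{Ca}. On the blow-ups of $\mathbb P^2$ at two and three points, large sets of classes were treated in \cite{CLW,Le}. Luo and Chen verified stability for all classes on the first of these (see the account in \cite{DM}). In the other direction, Donaldson \cite{Do} found unstable toric surfaces. Wang and Zhou \cite{WZ1} found one with nine fixed points and expected that there is none with seven. Later they proposed an example with eight \cite{WZ2}. Recently Delcroix and Mohammadi \cite{DM} showed that the argument for this example fails. They searched all fifteen families of Delzant octagons numerically, found no unstable one, and left the question open. We answer it.

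\begin{theo}\label{main}
Let $M$ be a smooth compact toric surface with at most eight fixed points, that is, with $c_1^2(M)\geq4$. Then every K\"ahler class on $M$ contains an extremal metric. Moreover, on every Delzant polygon with at most eight vertices, $\cL(f)>0$ for all continuous convex functions $f$ that are not affine.
\end{theo}

\begin{rem}
By the example of \cite{WZ1}, eight cannot be replaced by nine. The theorem also shows that a class on $M$ contains a metric of constant scalar curvature exactly when its Futaki invariant vanishes.
\end{rem}

Our starting point is the idea of \cite{WZ1} and Li--Zhou \cite{LZ}. If $\cL\geq0$, a convex function with $\cL(f)=0$ solves the homogeneous Monge-Amp\`ere equation. In dimension two it can therefore be replaced by a function with a single crease. In \cite{LZ} the crease is then moved in order to study strictly semistable Fano spherical varieties. We let the K\"ahler class vary instead, and exclude strict semistability on the whole K\"ahler cone.

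\begin{theo}\label{nocrease}
Let $P$ be a Delzant polygon with at most eight vertices. Assume that $\cL\geq0$ on convex functions. Then $\cL(\max\{\ell,0\})>0$ for every affine function $\ell$ that changes sign on $P$.
\end{theo}

Variations of a crease were used before in \cite{Do}, and for quadrilaterals in \cite{ACG,Se}. The new ingredient is Proposition \ref{key}. It bounds the boundary integral of a piece of $P$ by an area attached to the fan, and this area drops by at most $1/2$ under a blow-up. The proof needs no computer calculation.

The paper is organized as follows. Section 2 collects known results and reduces Theorem \ref{main} to Theorem \ref{nocrease}. Section 3 proves the inequality for concave functions. Section 4 excludes creases between parallel edges and sets up the remaining case, which is completed in Sections 5 and 6. A lattice computation is left to the Appendix.

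\section{Stability of toric surfaces}

\subsection{Delzant polygons}
We recall some facts from \cite[Section 2.5]{Fu}. Let $P$ be a Delzant polygon with $n$ edges, and let $\nu_F$ be the primitive outer normal of an edge $F$. If $F^\pm$ are the neighbours of $F$, its self-intersection is given by $\nu_{F^-}+\nu_{F^+}=-(F^2)\nu_F$. A blow-up inserts the sum of two adjacent normals, and a $(-1)$-edge can be contracted.

If all edges in a chain have self-intersection at most $-2$, the two normals bordering the chain make an angle less than $\pi$. The normals of the chain then lie in the triangle spanned by these two and $0$. If $F^2\geq1$ and $n\geq4$, then $-\nu_F$ is a normal. Indeed, it gives the minimal resolution of the cone spanned by $\nu_{F^\pm}$ when $F^2\geq2$, and its first blow-up when $F^2=1$.

A pair of edges with opposite normals is a \emph{fibration}, and each of the two is a \emph{section}. The other edges form two chains, the \emph{fibres}. A fibre with $N$ edges arises from a single edge by $N-1$ blow-ups. Draw the sections vertically. Then the slopes in a fibre begin and end with integers and include all integers in between. The denominator of a slope is the \emph{multiplicity} of the edge. Up to shear and reflection, the fibres with $N\leq4$ have slopes
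\begin{equation}\label{list}
(0),\ (0,1),\ (0,1,2),\ (0,\tfrac12,1),\ (0,1,2,3),\ (0,\tfrac12,1,2),\ (0,\tfrac13,\tfrac12,1).
\end{equation}
In each of them, the determinant of two normals taken from the fibre and the sections is at most $\max\{1,N-1\}$ in absolute value.

\subsection{The functional}
Write $\nu_F=\nu^xdx+\nu^ydy$, and let $d\sigma=|dx|/|\nu^y|=|dy|/|\nu^x|$ on $F$. Put
$$\cL(f)=\int_{\partial P}f\,d\sigma-\int_PAf\,dx\,dy,$$
where $A$ is the affine function for which $\cL$ vanishes on affine functions. We may use arbitrary affine coordinates, keeping the $\nu_F$ as linear forms. This multiplies $\cL$ by a positive constant. So does multiplying all $\nu_F$ by one positive number.

We use the following results, in which convex functions are continuous on $P$.
\begin{enumerate}
\item[(F1)] If the class of $P$ contains an extremal metric, then $\cL\geq0$ on convex functions \cite{Do}.
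\item[(F2)] If $\cL(f)>0$ for all non-affine convex $f$, then the class contains an extremal metric \cite[Theorem 1.3]{LLS}.
\item[(F3)] The set of classes containing an extremal metric is open \cite{LS}. On a toric surface it is not empty \cite{APS,WZ1}.
\item[(F4)] If $\cL\geq0$ on convex functions and $\cL(f)=0$ for a non-affine convex $f$, then $\cL(\max\{\ell,0\})=0$ for an affine $\ell$ that changes sign on $P$ (\cite[Theorem 4.1]{WZ1}; see also \cite[Theorem 1.1]{LZ}).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{nocrease}]
Let $P$ correspond to a K\"ahler class that is a limit of classes with extremal metrics. By (F1) and continuity, $\cL\geq0$ on piecewise linear convex functions, hence on all convex functions. By (F4) and Theorem \ref{nocrease}, $\cL(f)>0$ unless $f$ is affine. By (F2) the class contains an extremal metric. So the open non-empty set in (F3) is closed in the K\"ahler cone, and equals it.
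\end{proof}

\subsection{Null creases}
From now on we suppose that Theorem \ref{nocrease} fails. Thus $n\leq8$, $\cL\geq0$, and $\cL(\max\{\ell,0\})=0$. The crease $\{\ell=0\}$ has endpoints $Y,Z$ and cuts $P$ into two pieces. For a piece $\Pi$ put
$$\cL_\Pi(f)=\int_{\partial P\cap\Pi}f\,d\sigma-\int_\Pi Af.$$
Let $E\ni Y$ and $E'\ni Z$ be the edges that bound one of the pieces next to the crease. Coordinates are \emph{adapted} if $Y=(0,0)$ and $Z=(1,0)$. In such coordinates write
$$A=a(x)+by,\qquad \alpha=1/|\nu_E^x|,\qquad\beta=1/|\nu_{E'}^x|.$$
Note that $a,\alpha,\beta$ do not depend on the choice of the $y$-axis.

\begin{lem}\label{null}
On each piece, $\cL_\Pi$ vanishes on affine functions and is nonnegative on piecewise linear convex functions. Moreover,
\begin{equation}\label{Q}
\int_0^1au^2\,dx\leq\alpha u(0)^2+\beta u(1)^2\quad\text{for all affine $u\geq0$ on $[0,1]$.}
\end{equation}
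\end{lem}

\begin{proof}
Let $\Pi=P\cap\{y\geq0\}$. For affine $f$, the function $t\mapsto\cL(\max\{y+tf,0\})$ has a minimum at $0$, with derivative $\cL_\Pi(f)$. This proves the first claim. If $f>0$ is piecewise linear and convex, then $\cL(\max\{f+ty,0\})\to\cL_\Pi(f)$ as $t\to+\infty$. This proves the second. Finally, let $\Pi$ be the piece that defines $E$ and $E'$. As $t\to0^+$,
$$0\leq\cL_\Pi(\max\{tu-y,0\})=\frac{t^2}2\Big(\alpha u(0)^2+\beta u(1)^2-\int_0^1au^2\Big)+O(t^3).\qedhere$$
\end{proof}

If $\Pi=\{0\leq x\leq1,\ 0\leq y\leq h(x)\}$, the equation $\cL_\Pi(y)=0$ reads
\begin{equation}\label{moment}
\frac{2b}3\int_0^1h^3=2\int_{\partial P\cap\Pi}y\,d\sigma-\int_0^1ah^2.
\end{equation}

\section{An inequality for concave functions}

Let $h\geq0$ be a non-zero concave piecewise linear function on $[0,1]$. Integrals without limits are over $[0,1]$. Since $h/(1-x)$ is nondecreasing and $h/x$ is nonincreasing, the barycentre of $h^2dx$ lies in $[\frac14,\frac34]$. Hence there is a unique affine function $u=u_h\geq0$ with
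\begin{equation}\label{match}
\int fh^2=\int fu^2\quad\text{for all affine }f.
\end{equation}
If $h\neq u$, the concave function $h-u$ changes sign twice. So in all cases $h(0)\leq u(0)$ and $h(1)\leq u(1)$.

For an interval $J=[x_1,x_2]$, let $G_J(x,t)$ be the Dirichlet Green function of $-d^2/dx^2$ on $J$. On $[0,1]$, $h$ is a nonnegative combination of the functions $G_t=G_{[0,1]}(\cdot,t)/(t(1-t))$, including the limits $G_0=1-x$ and $G_1=x$. They satisfy
\begin{equation}\label{tent}
\int xG_t=\frac{1+t}3\int G_t,\qquad\int x(1-2x)G_t=-\frac{t^2}3\int G_t.
\end{equation}
In particular $\int x(1-2x)h\leq0$.

For a non-zero affine $u\geq0$ with end values $u_0,u_1$, set $\Sigma=u_0^2+4u_0u_1+u_1^2$ and
$$a_u=\frac{12u_0u_1+6(u_0^2-u_1^2)(1-2x)}\Sigma,\qquad\gamma=\frac{(u_0+u_1)(u_1-u_0)^2}\Sigma.$$
The quartic $\Theta=x(1-x)\big(u-\gamma x(1-x)\big)$ satisfies $-\Theta''=a_uu$, $\Theta'(0)=u_0$ and $\Theta'(1)=-u_1$ (compare the trapezium in \cite{Sz}). Hence
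\begin{equation}\label{au}
\int a_uuf=u_0f(0)+u_1f(1)\quad\text{for all affine }f.
\end{equation}
We also have
\begin{equation}\label{gamma}
\frac{2(u_1-u_0)^2}{3(u_0+u_1)}\leq\gamma\leq\max\{u_0,u_1\},
\end{equation}
and the upper bound gives $\Theta\geq0$.

\begin{lem}\label{green}
Let $J=[x_1,x_2]\subset[0,1]$ and $t\in J$. Put $U_1=\int_{x_1}^tu$ and $U_2=\int_t^{x_2}u$. Then
\begin{gather}
\int_Ja_uu\,\frac{x_2-x}{|J|}\leq u(x_1),\qquad\int_Ja_uu\,\frac{x-x_1}{|J|}\leq u(x_2),\label{ends}\\
\int_Ja_uu\,G_J(x,t)\,dx\leq\frac{U_1U_2}{U_1+U_2}.\label{kink}
\end{gather}
\end{lem}

\begin{proof}
By symmetry it suffices to prove the first inequality in \eqref{ends}. Call its left side $I$. If $x_1=0$, then $I=u_0-\Theta(x_2)/x_2\leq u_0$. For $x_1>0$ there are two cases.

\emph{Case-1.} $u$ is nonincreasing. Then so is $a_u$. Put $l=|J|$ and $r(x)=-u'/u(x)$, so that $r(x_1)\geq r(0)$. We have
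$$\frac{lI}{u(x_1)}=\int_0^l(l-s)a_u(x_1+s)(1-r(x_1)s)\,ds\leq\int_0^l(l-s)a_u(s)(1-r(0)s)\,ds.$$
Here we used $\int_0^l(l-s)s\,a_u(s)\,ds=l^3a_u(l/2)/6\geq0$. The right side is at most $l$, by the case $x_1=0$.

\emph{Case-2.} $u$ is increasing. Then so is $a_u$. The number $I$ is the mean over $J$ of the primitive of $a_uu$ vanishing at $x_1$. This primitive first decreases, if at all, and then increases. So once $I$ is positive it increases with $x_2$, and we may take $x_2=1$.

Normalize $u_1=1$, $u_0=1-r$, and write $x=x_1$. Then $I=\Theta'(x)+\Theta(x)/(1-x)$, and the claim becomes
$$(1-x)\big(2r-\gamma(2-3x)\big)\leq1.$$
This is clear if $x\geq\frac23$ or $r\leq\frac12$. Otherwise \eqref{gamma} and $(5r-4)^2\geq0$ give $\gamma\geq\frac{16}{27}(2r-1)\geq\frac47(2r-1)$. The left side is then at most $\max\{1,(1-x)(6+12x)/7\}=1$. This proves \eqref{ends}.

For $J=[0,1]$, the left side of \eqref{kink} is $\Theta(t)$. The right side is
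$$t(1-t)\Big(u(t)-\frac{(u_1-u_0)^2}{2(u_0+u_1)}t(1-t)\Big),$$
so \eqref{kink} follows from \eqref{gamma}. For general $J$, let $a_J$ be the affine function that gives equality in both parts of \eqref{ends}. By \eqref{au} and rescaling, \eqref{kink} holds with $a_J$ in place of $a_u$. By \eqref{ends}, $a_u\leq a_J$ at the barycentres of $u(x_2-x)dx$ and $u(x-x_1)dx$ on $J$. The barycentre of $uG_J(x,t)dx$ lies between these two points, and \eqref{kink} follows.
\end{proof}

\begin{prop}\label{key}
Let $\varphi$ be continuous on $[t_0-\lambda,t_0+\lambda]$, with mean $\bar\varphi$. Suppose that $w(x)\geq\varphi(t)-th'(x)$ for all $x$ and $t$. Then $u=u_h$ satisfies
$$\lambda(u_0^2+u_1^2)+2\bar\varphi\int h\leq(\lambda-t_0)h(0)^2+(\lambda+t_0)h(1)^2+2\int wh.$$
\end{prop}

\begin{proof}
Replacing $w$ by $(w+t_0h'-\bar\varphi)/\lambda$, we may assume $t_0=\bar\varphi=0$ and $\lambda=1$. For $z>0$ put $k=\max\{h-zu,0\}$, and let $J=[x_1,x_2]$ be its support. Let $\kappa$ be the measure $-h''$ on the interior of $J$.

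On $J$, $k$ is the sum of $\int G_J(\cdot,t)\,d\kappa(t)$ and an affine function. The latter vanishes at $x_1$ unless $x_1=0$, and at $x_2$ unless $x_2=1$. By Lemma \ref{green},
$$\int a_uuk\leq u_0k(0)+u_1k(1)+\int_JUF(1-F)\,d\kappa,\qquad U=\int_Ju,\quad F(x)=\frac1U\int_{x_1}^xu.$$
Now use the hypothesis with $t=2F(x)-1$. This is uniformly distributed on $[-1,1]$ with respect to $u\,dx$ on $J$. Hence
$$\int_Jwu\geq U\int_J(1-2F)F'h'=\int_JUF(1-F)\,d\kappa.$$
Combining the two inequalities and integrating over $z$, we get $\int a_uh^2\leq h(0)^2+h(1)^2+2\int wh$. By \eqref{match} and \eqref{au}, the left side is $u_0^2+u_1^2$.
\end{proof}

Suppose that $\Pi=\{0\leq y\leq h(x)\}$ is a piece. Suppose also that each vector $e=(t,\varphi(t))$ satisfies $\nu_F(e)\leq1$ for all edges $F$ of $P$ that bound $\Pi$. On the graph of $h$ write $d\sigma=w\,dx$. There the condition says $w\geq\varphi(t)-th'$. On a vertical edge at $x=0$ it says $d\sigma\geq(\lambda-t_0)dy$, and at $x=1$ it says $d\sigma\geq(\lambda+t_0)dy$. So Proposition \ref{key} gives
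\begin{equation}\label{arc}
2\int_{\partial P\cap\Pi}y\,d\sigma\geq\lambda(u_0^2+u_1^2)+2\bar\varphi\int h.
\end{equation}

We will also use the following elementary fact. Let $\Delta=\{y\leq\varphi(x)\}$, where $\varphi$ is concave, may take the value $-\infty$ outside a half-line, and tends to $-\infty$ in both directions. Then the largest mean of $\varphi$ over an interval of length $2\lambda$ is
\begin{equation}\label{bath}
\min_z\Big(z+\frac1{2\lambda}\,\mathrm{Area}\big(\Delta\cap\{y\geq z\}\big)\Big).
\end{equation}
This number is unchanged by the shears $x\mapsto x+ty$.

\begin{lem}\label{taper}
If $h\leq H(1-x)$, then
$$\int h^3\leq\frac{3H}4\int h^2\leq\frac{H^2}2\int h,\qquad u_h(1)^2\leq\frac{2H}5\int h.$$
\end{lem}

\begin{proof}
Take $H=1$. The length $j(z)$ of $\{h>z\}$ is concave on its support, with $j(0)=1$ and $j\leq1-z$. So $j/(1-z)$ is nonincreasing. The first two inequalities follow by comparing the moments of $j$ with those of $1-z$.

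The region under $h$ is also the region under a concave function of $1-x-y\in[0,1]$. So the mean of $1-x-y$ against $y\,dx\,dy$ is at least $\frac14$. This gives
$$\int(\tfrac34-x)h^2\geq\frac23\int h^3\geq\frac23\Big(\int h^2\Big)^2\Big/\int h.$$
We may assume $u_1>0$. Put $t=u_0/u_1$ and use \eqref{match}. We obtain $9t(2t+1)\int h\geq8(1+t+t^2)^2u_1^2$. It remains to note that
$$16(1+t+t^2)^2-45t(2t+1)=(4t-3)^2(t^2+\tfrac72t+\tfrac53)+(\tfrac{19}3t^2-\tfrac92t+1)>0.\qedhere$$
\end{proof}

\section{The two sides of a crease}

\subsection{The surplus of a chain}
Let $F_1,\dots,F_k$ be consecutive edges following an edge $F_0$, with normals strictly on one side of the line $\mathbb R\nu_{F_0}$. For a vector $e$, use the coordinates $t=\nu_{F_0}(e)$ and $z=\nu_{F_1}(e)$. Let $\phi(t)$ be the largest $z$ such that $\nu_{F_i}(e)\leq1$ for $1\leq i\leq k$. We call
$$S=\frac12\int_{-1}^1\phi(t)\,dt$$
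the \emph{surplus} of the chain seen from $F_0$. It does not change if a multiple of $t$ is added to $z$.

Inserting $\nu+\nu'$ between adjacent normals removes at most the triangle
$$\{\nu(e)\leq1,\ \nu'(e)\leq1,\ \nu(e)+\nu'(e)>1\},$$
which has area $\frac12$. So a blow-up lowers $S$ by at most $\frac14$. A single edge has $S=1$. Therefore
\begin{equation}\label{fibre}
S\geq\frac{5-N}4\quad\text{for a fibre with $N$ edges, or an initial part of it.}
\end{equation}

\begin{prop}\label{parallel}
The edges $E$ and $E'$ are not parallel.
\end{prop}

\begin{proof}
Suppose they are, and take the $y$-axis along them. Then $\alpha=\beta$, and both pieces are graphs over the crease. The two fibres have at most six edges in total. By \eqref{fibre}, both have $S\geq0$ and one has $S>0$.

Apply \eqref{arc} to the upper piece, with $\lambda=\alpha$, $t_0=0$ and the largest admissible $\varphi$. Then $\bar\varphi$ is a positive multiple of $S$. By \eqref{Q}, \eqref{moment} and \eqref{match}, $b\geq0$, and $b>0$ if $S>0$. The lower piece gives the opposite signs, a contradiction.
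\end{proof}

\subsection{Non-parallel edges}
The lines of $E$ and $E'$ now meet at a point $O$. Let $P_+$ be the piece contained in the triangle $YZO$, and $P_-$ the other piece. An edge other than $E,E'$ is \emph{near} if its normal lies in the open cone $\mathcal K$ spanned by $\nu_E$ and $\nu_{E'}$. Otherwise it is \emph{far}. Near edges bound $P_+$ and far edges bound $P_-$.

We label $E,E'$ so that $a$ is nonincreasing, and normalize $O=(0,1)$ and $\alpha=1$. Then
$$\nu_E=-dx,\qquad\nu_{E'}=\frac{dx+dy}\beta,\qquad a=m+6\theta(1-2x),\quad\theta\geq0.$$
Let $y=-W(x)$, $0\leq x\leq X$, be the lower boundary of $P_-$. Over $[0,1]$ its upper boundary is the crease, and over $[1,X]$ it lies in $\{y\leq1-x\}$.

\begin{lem}\label{xtest}
If $b\geq0$, then $m>0$. In particular there is at least one near edge.
\end{lem}

\begin{proof}
If $b\geq0$ and $m\leq0$, then \eqref{tent} gives $\int_{P_-}xA\leq6\theta\int x(1-2x)W\leq0$. This contradicts $\cL_{P_-}(x)=0$. If there is no near edge, $P_+$ is the triangle $YZO$. Its three moment equations give $A=6(1-\beta)(1-2x)+12\beta y$, so $m=0$ and $b>0$.
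\end{proof}

Put $d=|\det(\nu_E,\nu_{E'})|$, computed in the lattice. Contract near $(-1)$-edges until none is left. Let $r$ be the number of contractions, and set
$$\rho=1-dr/4.$$
We call the crease \emph{fibred} if there is a fibration neither of whose sections is near. Then $\mathcal K$ lies on the side of one fibre. We write $N_+$ for the number of edges of that fibre and $N_-$ for the other. Thus $N_++N_-\leq6$.

Let $\varepsilon$ be the largest number such that $\int(a+\varepsilon)u^2\leq\max\{1,\beta\}(u_0^2+u_1^2)$ for all affine $u\geq0$. By \eqref{Q}, $\varepsilon\geq0$.

\begin{lem}\label{near}
Suppose the crease is fibred. Then $\rho\geq(5-N_+)/4\geq0$, and $\partial_vA\geq0$ whenever $\nu_E(v)\geq0$ and $\nu_{E'}(v)\geq0$. Moreover,
\begin{equation}\label{b}
b\geq6\rho\min\{1,\beta\}+2\varepsilon.
\end{equation}
\end{lem}

\begin{proof}
If $r\geq1$, the contracted fibre has $N_+-r\leq4$ edges. So \eqref{list} gives
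\begin{equation}\label{d}
d\leq\max\{1,N_+-r-1\}.
\end{equation}
As $N_+\leq5$, it follows that $dr\leq N_+-1$. This proves the bound on $\rho$.

After the contractions, every near normal is $p\nu_E+q\nu_{E'}$ with $p,q\geq0$ and $p+q\leq1$. The chain made of the near edges and $E'$ then has surplus $1/d$ seen from $E$. Before the contractions its surplus is therefore at least $\rho/d$. The same holds with $E$ and $E'$ exchanged.

Let $\Delta$ be the set of vectors $e$ with $\nu(e)\leq1$ for the normals of $E$, $E'$ and the near edges. The $y$-component of $e$ is $\nu_E(e)+\beta\nu_{E'}(e)$. Put $\lambda=\max\{1,\beta\}$. If $\beta\leq1$, the upper boundary of $\Delta$ has mean height at least $\beta\rho$ over $-1\leq x\leq1$. If $\beta\geq1$, shear so that $E'$ is vertical. Then it has mean height at least $\rho$ over $-\beta\leq x\leq\beta$.

For any non-zero $v$ as in the statement, shear so that $v$ is vertical. By \eqref{bath}, there is still an interval of length $2\lambda$ over which the mean height is at least $\rho\min\{1,\beta\}$. In these coordinates $P_+$ is the region under a concave function $h$. By \eqref{moment}, \eqref{match} and \eqref{arc},
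$$\frac23\,\partial_yA\int h^3\geq2\rho\min\{1,\beta\}\int h+\varepsilon\int h^2.$$
So $\partial_vA\geq0$. In the original coordinates $h\leq1-x$, and Lemma \ref{taper} gives \eqref{b}.
\end{proof}

\begin{lem}\label{cases}
If the crease is not fibred, there is a far edge $R$ with $R^2\geq1$ such that $-\nu_R$ is the normal of a near edge.
\end{lem}

\begin{proof}
A far edge with $F^2=0$ has neighbours with opposite normals, which would make the crease fibred. Suppose all far edges have negative self-intersection. Their chain turns through more than $\pi$. So successive contractions of far $(-1)$-edges must produce a far edge of self-intersection $0$, and again the crease is fibred. Hence some far edge has $R^2\geq1$. Then $-\nu_R$ is a normal, and it is near because the crease is not fibred.
\end{proof}

\section{Far edges of nonnegative self-intersection}

\begin{lem}\label{sign}
Let $R$ be a far edge with $R^2\geq0$. Let $v$ be parallel to a neighbour of $R$, with $\nu_R(v)=-1$. Then $\nu_F(v)\geq0$ for all $F\neq R$, and $\partial_vA<0$.
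\end{lem}

\begin{proof}
The two neighbours of $R$ give the values $0$ and $R^2$, and the other normals lie between theirs. So each $\nu_F(v)$, $F\neq R$, is a nonnegative integer.

Take coordinates with $v=\partial_y$ and $R\subset\{y=0\}$. Then $P_-=\{0\leq y\leq g(x)\}$ with $g$ concave. On $R$ we have $d\sigma=dx$. On the graph of $g$ we have $d\sigma=w\,dx$ with $w\leq1$, and $w=0$ on the crease. The function $y-g(x)/2$ is convex, so Lemma \ref{null} gives
$$0\leq\cL_{P_-}(y-g/2)=\frac12\int_R(w-1)g\,dx-\frac{\partial_vA}{12}\int_Rg^3\,dx.$$
The first integral is negative, which proves the lemma.
\end{proof}

\begin{prop}\label{negative}
The crease is fibred, and all far edges have negative self-intersection.
\end{prop}

\begin{proof}
For a fibred crease, Lemmas \ref{near} and \ref{sign} exclude a far edge with $R^2\geq0$. So suppose the crease is not fibred, and take $R$ as in Lemma \ref{cases}. In this proof we do not use the labelling and normalization of Section 4.2.

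Put $D=R^2$ and let $L$ be the edge opposite to $R$. Let $\nu_1,\nu_2$ be the normals of the neighbours of $R$, so that $\nu_L=(\nu_1+\nu_2)/D$. The edges $E,E'$ lie in different fibres. Label them so that $\tau=Z-Y$ satisfies $\nu_L(\tau)\leq0$, and number the fibres so that
$$\nu_{E'}=k\nu_1+l\nu_L,\qquad\nu_E=k'\nu_2+l'\nu_L,\qquad k,k'\geq1,\quad l,l'\geq0.$$
Put $c_1=\nu_1(\tau)$ and $c_2=-\nu_2(\tau)$. Since $\nu_{E'}(\tau)>0$ and $\nu_L(\tau)\leq0$, we have $0<c_1\leq c_2$.

Let $v$ satisfy $\nu_1(v)=1$ and $\nu_2(v)=0$. Use adapted coordinates with basis $(\tau,v)$, and set $\lambda=1/c_2$. Then $\alpha=1/|\nu_E(\tau)|\leq\lambda$. The piece $P_+$ lies under a concave function $h\leq H(1-x)$, where $H=\nu_{E'}(\tau)/\nu_{E'}(v)$. Since $\beta=1/\nu_{E'}(\tau)$, we get
$$(\beta-\lambda)H=\frac{1+l/D}{k+l/D}-\frac{c_1}{c_2}\leq1-\frac{c_1}{c_2}.$$
By \eqref{Q}, \eqref{match} and Lemma \ref{taper}, $u=u_h$ satisfies
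\begin{equation}\label{upper}
\int ah^2\leq\lambda(u_0^2+u_1^2)+\frac25\Big(1-\frac{c_1}{c_2}\Big)\int h.
\end{equation}

For a vector $e$ write $e_i=\nu_i(e)$. Its components are $x=-\lambda e_2$ and $y=e_1+c_1e_2/c_2$. Proposition \ref{app} in the Appendix provides $\kappa\geq\frac15$ and an arc over $-\kappa-1\leq e_2\leq-\kappa+1$ with two properties. All $\nu_F$ with $F\neq R$ are at most $1$ on it, and $e_1$ has mean at least $\kappa$. So \eqref{arc} applies with $\bar\varphi\geq\kappa(1-c_1/c_2)$. Together with \eqref{moment} and \eqref{upper}, it gives $\partial_vA\geq0$. This contradicts Lemma \ref{sign}.
\end{proof}

\section{Far edges of negative self-intersection}

We return to the normalization of Section 4.2. By Proposition \ref{negative} the crease is fibred, so \eqref{b} holds. By Lemma \ref{xtest}, $m>0$.

\subsection{Consequences of the second variation}
Inequality \eqref{Q} now reads
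\begin{equation}\label{Q2}
(3-3\theta-m)u_0^2-mu_0u_1+(3\beta+3\theta-m)u_1^2\geq0\quad\text{for }u_0,u_1\geq0.
\end{equation}
Taking $(u_0,u_1)=(1,0),(0,1),(1,1),(2,1),(4,1)$, we get
\begin{equation}\label{lin}
\begin{gathered}
m\leq3-3\theta,\qquad m\leq3\beta+3\theta,\qquad m\leq1+\beta,\\
7m+9\theta\leq12+3\beta,\qquad7m+15\theta\leq16+\beta.
\end{gathered}
\end{equation}
In particular $\theta<1$. The largest values of $m$ allowed by \eqref{Q2} for $\beta=0$ and $\beta=1$ are
$$m_0(\theta)=2-2\sqrt{1-3\theta+3\theta^2},\qquad m_1(\theta)=4-2\sqrt{1+3\theta^2}.$$
Both are concave, $0\leq m_0\leq3\theta$, and $m_1$ is decreasing with $m_1\geq2-2\theta$. Thus
\begin{equation}\label{eps}
\varepsilon=m_1(\theta)-m\ \ \text{if }\beta\leq1,\qquad\varepsilon\geq\max\{\beta-1,\tfrac{11}3m-8\}\ \ \text{if }\beta\geq1.
\end{equation}
To see the second part, note that $\varepsilon=\beta m_1(\theta/\beta)-m\geq2\beta-2\theta-m$. By \eqref{lin} this is at least $\frac{11}3m-8$. Since $\theta\geq0$, it suffices to test the definition of $\varepsilon$ on functions with $u_0\geq u_1$. For these $\int u^2\leq u_0^2$, so \eqref{Q} gives $\varepsilon\geq\beta-1$.

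\begin{lem}\label{c}
Let $c=\max\{0,m-m_0(\theta)\}$. Then $\int(a-c)u^2\leq u_0^2$ for all affine $u\geq0$, and $a\leq c$ on $[1,\infty)$. Moreover,
$$c^2<\beta\big(6\min\{1,\beta\}+\tfrac83\varepsilon\big).$$
\end{lem}

\begin{proof}
The first two claims follow from the definition of $m_0$ and from $m_0\leq3\theta$. If $\beta\geq1$, then $c^2\leq(1+\beta)^2<6\beta+\frac83\beta(\beta-1)$, and we use \eqref{eps}.

Let $\beta\leq1$. We may assume $c>\frac{22}9\beta$, since $(\frac{22}9)^2<6$. The discriminant condition in \eqref{Q2} can be written as
$$c(4-m-m_0)\leq4\beta(3-3\theta-m).$$
Here $4-m-m_0>0$ and $4(3-3\theta-m)\leq3(4-m-m_0)$. So $c\leq3\beta$. The assumption on $c$ gives $14c<20-108\theta+8m_0\leq20-84\theta$. Hence
$$\varepsilon=m_1-m_0-c\geq2-5\theta-c>\tfrac38c.$$
It follows that $6\beta^2+\frac83\beta\varepsilon>\frac23c^2+\frac13c^2$.
\end{proof}

\subsection{Two tests on $P_-$}
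The \emph{lower chain} consists of the edges that form the graph $y=-W(x)$. Let $S$ be its surplus seen from $E$.

\begin{prop}\label{test1}
It is impossible that $dS\geq\frac14$ and $\rho dS\geq\frac3{16}$.
\end{prop}

\begin{proof}
Suppose both hold, and put $\bar w=\beta dS$. By \eqref{b} and Lemma \ref{c}, $c^2<\frac{16}3b\bar w$. Hence
\begin{equation}\label{cubic}
2\bar wt-ct^2+\tfrac23bt^3>0\quad\text{for all }t>0.
\end{equation}
Write $d\sigma=w\,dx$ on the lower chain. Its first edge has $w=\beta d$. By the definition of $S$, there is a concave $\varphi$ on $[-1,1]$ with mean $\bar w$ such that $w\geq\varphi(t)-tW'$. In particular $w\geq\varphi(0)\geq\bar w$.

Apply Proposition \ref{key} to $W$ on $[0,1]$. Using $u_W(1)\geq W(1)$ and Lemma \ref{c}, we get
$$\int(a-c)W^2\leq u_W(0)^2\leq W(0)^2+2\int(w-\bar w)W.$$
So the part of $P_-$ over $[0,1]$ contributes at least $\int(2\bar wW-cW^2+\frac23bW^3)>0$ to $2\cL_{P_-}(-y)$.

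For $x>1$ we have $A\leq c-b|y|$. The integral of $2A|y|$ over a vertical slice is therefore at most $\max\{0,cW^2-\frac23bW^3\}$. By \eqref{cubic}, this is at most the boundary term $2wW$. Thus $\cL_{P_-}(-y)>0$, contradicting Lemma \ref{null}.
\end{proof}

\begin{prop}\label{test2}
The following cannot hold together with $\mu\in\{1,2,3\}$:
\begin{enumerate}
\item $\rho\geq\mu/4$;
\item every far normal is $-p\nu_E-q\nu_{E'}$ with $p\leq\mu$;
\item the upper boundary of $P_-$ over $[1,X]$ lies in $E'$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply the divergence theorem to the field $x(\partial_x-\partial_y)$ on $P_-$. It gives $\sum_Fp_F\int_Fx\,d\sigma=|P_-|+\frac12$, the sum being over far edges. On $E'$ we have $d\sigma=\beta\,dx$. So $\cL_{P_-}(x)=0$ implies
\begin{equation}\label{goal}
\int_{P_-}\Big(xA-\frac1\mu\Big)\geq\frac1{2\mu}+\beta\int_1^Xx\,dx.
\end{equation}
We show that the part over $[1,X]$ is at most the second term, and that the part over $[0,1]$ is less than the first. By \eqref{b}, $b\geq\frac32\mu\min\{1,\beta\}+2\varepsilon$.

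\emph{The part over $[1,X]$.} Put $z=a(1)=m-6\theta$. If $z\leq0$, then $A\leq0$ there. Let $z>0$, so that $\theta<\frac13$. We claim that $b\geq1$. This is clear for $\beta\geq\frac23$. For smaller $\beta$ we have $\varepsilon\geq\frac53-m\geq\frac23-\beta$, so $b\geq\frac43-\frac\beta2\geq1$.

Write $-y=x-1+t$ with $t\geq0$. Since $1/x\geq2-x$ and $b\geq1$,
$$xA-1/\mu\leq x(z-1/\mu-bt).$$
Hence it suffices to check $(z-1/\mu)_+^2\leq2b\beta$. By \eqref{lin}, $z\leq\min\{3\beta,1+\beta\}$.
\begin{itemize}
\item If $\mu=1$, then $z-1\leq\beta\leq2b$.
\item If $\mu\geq2$ and $\beta\leq1$, then $z-\frac13\leq\frac73\beta$ and $b\geq3\beta$.
\item If $\mu\geq2$ and $\beta\geq1$, then $z-\frac13\leq\frac53\beta$ and $b\geq2\beta$.
\end{itemize}
In each case the inequality holds.

\emph{The part over $[0,1]$.} It equals $I=\int\big(xaW-\frac b2xW^2-W/\mu\big)$.

\emph{Case-1.} $\theta\leq\frac12$. By \eqref{tent} we may replace $a$ by $m$. Maximizing over $W$ pointwise gives
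$$I\leq\int\frac{(mx-1/3)_+^2}{2bx}\leq\frac{J(m)}{4b},\qquad J(m)=\frac{(m-1/3)_+^3}m.$$
So it is enough to prove $J(m)<3\min\{1,\beta\}+\frac43\varepsilon$. The function $J$ is convex and nondecreasing. Its values at $m=1,\frac43,2,\frac94,3$ are less than $0.3,\ 0.76,\ 2.32,\ 3.13,\ 6.33$ respectively.

If $\beta\leq1$, then $m\leq2$ and $m_1(\theta)>\frac43$. The right side is at least $3(m-1)_++\frac43(\frac43-m)_+$. This piecewise linear function takes the values $\frac49,1,3$ at $m=1,\frac43,2$, and it is decreasing for $m\leq1$.

If $\beta\geq1$, then by \eqref{eps} the right side is at least $3+\frac43\max\{0,m-2,\frac{11}3m-8\}$. This takes the values $3,\frac{10}3,7$ at $m=2,\frac94,3$. In both cases the claim follows from the convexity of $J$.

\emph{Case-2.} $\theta\geq\frac12$. Then $m\leq\frac32$. By \eqref{tent},
$$\int xaW\leq\max_t\Big(\frac{m(1+t)}3-t^2\Big)\int W\leq\frac{3m}8\int W.$$
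So $I\leq0$ unless $\mu\geq2$ and $m>\frac89$, which we now assume. Since $\int xW^2\geq\frac14(\int W)^2$, we have $I\leq\frac2b(\frac38m-\frac13)^2$. It is enough to prove
$$b>\tfrac43\big(\tfrac98m-1\big)^2.$$
If $\beta\geq\frac12$, then $b\geq\frac32$ and the right side is less than $1$. If $\beta\leq\frac12$, the right side is at most $(1+9\beta)^2/48\leq\frac1{48}+\frac54\beta$. By concavity $m_1(\theta)\geq\frac83(1-\theta)$, and \eqref{lin} gives $\varepsilon\geq(11m-8-8\beta)/45$. Thus $b\geq3\beta+2\varepsilon>2\beta+\frac1{15}$, as required.

Both cases contradict \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{nocrease}}
Consider a fibration with no near section. Its far fibre has $N_-\geq2$, since a single edge would have self-intersection $0$. Also $N_+\geq2$, by Lemma \ref{xtest}.

Draw the sections vertically, with $L$ on the left, $R$ on the right and the fibre on the side of $\mathcal K$ on top. Let $s_1>\dots>s_{N_+}$ be the top slopes and $t_1<\dots<t_{N_-}$ the bottom slopes, from left to right. Then
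$$L^2=t_1-s_1,\qquad R^2=s_{N_+}-t_{N_-}.$$
When $E$ is on top we write $s_E$ for its slope. There are three cases.

\emph{Case-1.} $E$ is a section of some fibration. Use that fibration. The lower chain is its far fibre. By \eqref{fibre} and Lemma \ref{near}, $S\geq(5-N_-)/4$ and $\rho\geq(5-N_+)/4$. Since $N_\pm\geq2$ and $N_++N_-\leq6$, we get $S\geq\frac14$ and $\rho S\geq\frac3{16}$. This contradicts Proposition \ref{test1}.

\emph{Case-2.} $E$ is not a section of any fibration, and some fibration has two far sections. Then $N_+\in\{3,4\}$, and $\rho\geq\frac12$ by \eqref{d}. Reflect so that $E$ is to the left of $E'$, and shear so that $s_{N_+}=0$. Then $E$ is the first top edge, or the second one when $N_+=4$.

Both sections have negative self-intersection, so $t_1<s_1$ and $t_{N_-}>0$. Also $s_E$ is not a bottom slope. Hence, if $s_E$ is an integer, then $s_E>t_{N_-}\geq1$. The lower chain consists of the top edge to the left of $E$ (if any), the edge $L$, and the bottom edges of slope less than $s_E$. By \eqref{list}, the possibilities are as follows. The last column lists $|\det(\nu_E,\nu_F)|$ along the lower chain.
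$$\begin{array}{l|l|l}
s_E&\text{bottom slopes}&\text{lower chain}\\\hline
3&(1,2)\text{ or }(0,1)&(1,2,1)\text{ or }(1,3,2)\\
2,\ \text{first edge}&(0,1)&(1,2,1)\\
2,\ \text{first edge},\ N_+=3&(-1,0,1)\text{ or }(0,\frac12,1)&(1,3,2,1)\text{ or }(1,2,3,1)\\
2,\ \text{second edge}&(0,1)&(1,1,2,1)\\
3/2&(1,2)\text{ or }(0,1)&(1,2,1)\text{ or }(1,2,3,1)\\
2/3&(0,1)&(1,3,2)\\
1/2&(0,1)&(1,2,1)
\end{array}$$
Each of these sequences begins the list of multiplicities of a fibre with at most four edges. So $S\geq\frac14$ by \eqref{fibre}. The value $d=1$ occurs only for top slopes $(2,\frac32,1,0)$ with $s_E=2$, and for $s_E=\frac12$. There the sequence is $(1,2,1)$ and $S\geq\frac12$. So always $dS\geq\frac12$, contradicting Proposition \ref{test1}.

\emph{Case-3.} Neither of the above holds. Since the crease is fibred, $E'$ is a section, say $E'=L$, and $E$ is on top. Again $s_E$ is not a bottom slope, and $t_{N_-}>s_{N_+}$.

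Suppose $t_1<s_E$. Then the integer $\max\{t_1,s_{N_+}\}$ is the slope of a bottom edge and of a top edge to the right of $E$. These two edges are far sections of another fibration, which is Case-2. So all bottom slopes exceed $s_E$. Hence all far edges belong to the lower chain, and condition (3) of Proposition \ref{test2} holds.

A far normal has $p\leq0$ unless the edge is at the bottom. In that case $p$ is its multiplicity divided by that of $E$. By \eqref{list}, condition (2) holds with $\mu=N_--1$. Finally $\rho\geq(5-N_+)/4\geq\mu/4$. This contradicts Proposition \ref{test2} and completes the proof.\qed

\section{Appendix: A lattice estimate}

Let $R$ be an edge with $D=R^2\geq1$ in a Delzant polygon with $4\leq n\leq8$. Let $\nu_1,\nu_2$ be the normals of its neighbours, in either order, and write $e_i=\nu_i(e)$. Put
$$\Delta=\{e:\nu_F(e)\leq1\text{ for all }F\neq R\}.$$
For $t\leq1$ let $\psi(t)=\max\{e_1:(e_1,t)\in\Delta\}$, and set
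$$\Gamma(\kappa)=\frac12\int_{-\kappa-1}^{-\kappa+1}\psi(t)\,dt-\kappa\qquad(\kappa\geq0).$$

\begin{prop}\label{app}
There is $\kappa\geq\frac15$ with $\Gamma(\kappa)\geq0$.
\end{prop}

\begin{proof}
The normals of the $i$-th fibre are $\nu_i$ and $n_i$ further vectors $k\nu_i+l\nu_L$, where $\nu_L=(\nu_1+\nu_2)/D$. The pairs $(k,l)$ arise from $(1,0)$ and $(0,1)$ by inserting sums of neighbours. Further blow-ups only shrink $\Delta$, so we may assume $n_1+n_2=4$.

The inequalities of the edges with self-intersection at most $-2$ follow from the others. So $\Delta$ is defined by $e_1\leq1$, $e_2\leq1$ and
$$ke_i+\frac lD(e_1+e_2)\leq1$$
for those inserted pairs $(k,l)$ that are $(-1)$-edges. We call them the \emph{leaves}. For $n_i=1$ the leaf is $(1,1)$. For $n_i=2$ it is $(2,1)$ or $(1,2)$. For $n_i=3$ it is one of $(3,1),(3,2),(2,3),(1,3)$, or there are two leaves $(2,1),(1,2)$.

\emph{Case-1.} $n_2=0$. On $[-1,1]$, the function $\psi(t-\frac15)-\frac15$ is the minimum of the functions $\delta-gt$, where
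$$\delta=\frac{D(5-k)}{5(Dk+l)},\qquad g=\frac l{Dk+l},$$
and $(k,l)$ runs over $(1,0)$ and the leaves. We have $k\leq5$ and $l\leq4k$, so $\delta\geq0$ and $0\leq g\leq\frac45$. By the trapezoid rule with nodes $-1,0,1$, we get $\Gamma(\frac15)\geq0$ provided that
\begin{equation}\label{pair}
|g-g'|\leq\delta+\delta'+2\min\delta
\end{equation}
for any two of these functions. This holds if one of them comes from $(1,0)$, which has $\delta=\frac45$ and $g=0$. There are at most two leaves, and the possible pairs are
\begin{gather*}
\{(3,1),(1,2)\},\quad\{(3,2),(1,2)\},\quad\{(2,1),(2,3)\},\\
\{(2,1),(1,3)\},\quad\{(3,1),(3,2)\},\quad\{(2,3),(1,3)\}.
\end{gather*}
In each pair $k,k'\leq3$ and $|kl'-k'l|\leq5$. Put $T=Dk+l$ and $T'=Dk'+l'$, with $T\leq T'$. Then $T\geq3$ and $T'\geq4$. After multiplication by $TT'/D$, the left side of \eqref{pair} is at most $5$, and the right side is at least $\frac25(3T+T')>5$.

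\emph{Case-2.} $n_2=1$, or $n_2=2$ and the second fibre has leaf $(1,2)$. Each row below lists points $(e_1,e_2)$ that lie in $\Delta$, as substitution shows. The last column is $\int e_1\,de_2$ along the broken line through them. In the first three rows $n_2=1$, and $k$ refers to the leaves of the first fibre.
$$\renewcommand{\arraystretch}{1.4}\begin{array}{l|l|c}
D\geq2&(\frac13,-\frac65),\ (\frac13,-\frac13),\ (0,\frac23),\ (-\frac25,\frac45)&\frac{193}{450}\\
D=1,\ k=3&(\frac12,-\frac65),\ (\frac13,-\frac13),\ (0,\frac12),\ (-\frac35,\frac45)&\frac{41}{100}\\
D=1,\ k\leq2&(\frac12,-\frac65),\ (\frac12,-\frac12),\ (0,\frac13),\ (-\frac35,\frac45)&\frac{251}{600}\\
n_2=2&(\frac12,-\frac65),\ (\frac12,-\frac12),\ (\frac13,0),\ (0,\frac13),\ (-\frac7{10},\frac45)&\frac{811}{1800}
\end{array}$$
Each integral exceeds $\frac25$. Since $\Delta$ is convex, $\Gamma(\frac15)>0$.

\emph{Case-3.} $n_1=n_2=2$ and both leaves are $(2,1)$. Take $\kappa=D/(2D+2)\geq\frac14$. The points $(1-\kappa,-1-\kappa)$, $(\kappa,\kappa)$ and $(-1-\kappa,1-\kappa)$ lie in $\Delta$. Along the broken line through them $\int e_1\,de_2=2\kappa$, so $\Gamma(\kappa)\geq0$.

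\emph{Case-4.} In the remaining cases $n_1\leq2$, and all edges of the first fibre have $k=1$. Exchanging the two fibres leads to Case-1 or Case-2.

The number $\Gamma(\kappa)$ is the mean of $e_1+e_2$ along the boundary of $\Delta$, over an interval of length $2$ in $e_2$. By \eqref{bath} with $y=e_1+e_2$, its maximum is unchanged when the fibres are exchanged. Hence $\max\Gamma\geq0$.

We have $\psi=1$ on $(-\infty,-1]$ and $\psi(0)\geq\frac15$. If $\psi(\frac45)\geq-1$, the concavity of $\psi$ gives
$$\Gamma(\tfrac15)\geq\tfrac12\big(\tfrac15+\tfrac35-\tfrac8{25}\big)-\tfrac15>0.$$
Otherwise $\Gamma'(\frac15)=\frac12\big(1-\psi(\frac45)\big)-1>0$. Since $\Gamma$ is concave, its maximum is then attained at some $\kappa>\frac15$.
\end{proof}

\end{document}
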